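\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\vol}{\mathrm{vol}}

\title{Bass note spectra of forms in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the set $\Spec(P)$ of minima of $|P|$ on unimodular lattices, for $\R$-isotropic forms $P$ of degree $n$ in $k\geq3$ variables. If $8\leq n<k$, then almost every $P$ has dense values on \emph{every} lattice, so that $\Spec(P)=\{0\}$. If $n>k$, the spectrum of every nonsingular $P$ contains an interval, and for $n\geq10k$ it equals an interval $[0,M_P]$ for almost every $P$. It is also an interval for every product of $n>(k+1)^2/4$ linear forms in general position, which extends Kotsovolis' theorem on binary forms to all dimensions.
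\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $P$ be a non-zero real form of degree $n$ in $k$ variables. For a unimodular lattice $\Lambda\subset\R^k$ put $m_P(\Lambda)=\inf_{v\in\Lambda\setminus0}|P(v)|$.
\begin{itemize}
\item Is there a lattice on which $P$ stays away from zero?
\item If so, which numbers occur as $m_P(\Lambda)$, and are there gaps between them?
\end{itemize}
Both questions belong to Mahler's theory of star bodies \cite{Mahler}, and both concern the set
$$\Spec(P)=\{m_P(\Lambda):\Lambda\text{ unimodular}\},$$
whose largest element we call $M_P$. The eigenvalues of $P(\partial_1,\dots,\partial_k)$ on the torus dual to $\Lambda$ are the numbers $(2\pi i)^nP(v)$, $v\in\Lambda$. Thus $\Spec(P)$ is the Euclidean case of Sarnak's bass note spectra \cite{Sarnak}.

We say that $P$ is \textit{$\R$-isotropic} if it has a non-trivial real zero. Otherwise $m_P$ is continuous and $\Spec(P)=(0,M_P]$. For $P=xy$ one obtains the Markoff spectrum, which has a discrete top, a fractal middle and Hall's ray at the bottom \cite{CF}. Binary forms of higher degree behave differently.

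\begin{thm}[Kotsovolis \cite{Kot}]\label{Kots}
If $P$ is an $\R$-isotropic binary form of degree $n\geq3$ without repeated factors, then $\Spec(P)=[0,M_P]$ and $M_P>0$.
\end{thm}

Kotsovolis suggests that the cause is the finiteness of the volume
$$V_P=\vol\{x:|P(x)|\leq1\},$$
although his proof, which rests on continued fractions, does not use it. For $k\geq3$ the model result is the Oppenheim conjecture.

\begin{thm}[Margulis \cite{Margulis}]
If $P$ is a non-degenerate indefinite quadratic form in $k\geq3$ variables and $\Lambda$ is a lattice, then $P(\Lambda)$ is either dense in $\R$ or contained in $c\Z$ for some $c$.
\end{thm}

The resulting ternary spectrum is studied in \cite{GGSW}. Margulis' theorem depends on a large group of symmetries, and the recent work on multidimensional Lagrange spectra \cite{CWZ,Kleinbock} depends on a diagonal flow. A nonsingular form of degree $n\geq3$ has only finitely many symmetries. For odd $n$ and $k$ very large in terms of $n$, Schmidt \cite{SchmidtOdd} proved that $\Spec(P)=\{0\}$. There are also metric theorems \cite{VanderKam,AM,KY} on the values of forms on \emph{almost every} lattice. These do not determine the spectrum: an indefinite ternary quadratic form has dense values on almost every lattice, and yet its spectrum is infinite.

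Our first result carries Theorem \ref{Kots} to all dimensions. Its statement for $k=2$ would be exactly that theorem.

\begin{thm}\label{Decomposable}
Let $k\geq3$ and $n>(k+1)^2/4$. Let $P$ be a real form which is a product of $n$ complex linear forms, any $k$ of them linearly independent. Then $\Spec(P)=[0,M_P]$ and $M_P>0$.
\end{thm}

This applies, for example, to the norm of $x_1+\alpha x_2+\dots+\alpha^{k-1}x_k$ for an algebraic number $\alpha$ of degree $n$. For arbitrary forms, we show that finite volume produces a Hall ray. Let $M_P^*$ be the essential supremum of $m_P$ with respect to Haar measure.

\begin{thm}\label{Ray}
Let $k\geq3$ and let $P$ be $\R$-isotropic with $V_P<\infty$. Then
$$[0,M_P^*)\subset\Spec(P)\qquad\text{and}\qquad M_P^*\geq(2/V_P)^{n/k}.$$
\end{thm}

A nonsingular $\R$-isotropic form has finite volume exactly when $n>k$. On the other side of this threshold we prove an Oppenheim theorem with no exceptional lattices. Let $\F$ be the space of real forms of degree $n$ in $k$ variables, with Lebesgue measure, and put
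$$N=\dim\F=\binom{n+k-1}{n},\qquad r=\lfloor N/k\rfloor.$$
We shall need the inequality
\begin{equation}\label{cond}
(k-n)r>nk^2.
\end{equation}
By Lemma \ref{Numerics} it holds in the following ranges, which contain all but $25$ of the pairs with $3\leq n<k$:
$$\begin{array}{c|cccccc} n&3&4&5&6&7&\geq8\\ \hline k\geq&19&10&9&8&9&n+1\end{array}$$
It is equivalent to the positivity of
$$\kappa_0=k-n-\frac{k^3}{r+k^2}.$$

\begin{thm}\label{Oppenheim}
Let $n\geq3$, assume \eqref{cond}, and let $0\leq\kappa<\kappa_0$. For almost every $\R$-isotropic $P\in\F$, for every unimodular lattice $\Lambda$ and every $\xi\in\R$,
$$\liminf_{R\to\infty}\frac{\#\{v\in\Lambda:|v|\leq R,\ |P(v)-\xi|\leq R^{-\kappa}\}}{R^{k-n-\kappa}}\geq2c_P,$$
where $c_P=\int_{P=0,\,|x|<1}|\nabla P|^{-1}\,dS>0$. In particular $P(\Lambda)$ is dense in $\R$ for every lattice $\Lambda$.
\end{thm}

The constant $2c_P$ is the one predicted by volume, as in the lower bound of Dani and Margulis \cite{DM} for quadratic forms. The limiting exponent predicted by volume is $k-n$, and $\kappa_0$ differs from it by an amount exponentially small in $n$.

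We can now state the main theorem.

\begin{thm}\label{Main}
Let $n,k\geq3$. For almost every $\R$-isotropic $P\in\F$:
\begin{enumerate}
\item if \eqref{cond} holds, and in particular if $8\leq n<k$, then $\Spec(P)=\{0\}$;
\item if $n>k$, then $\Spec(P)$ contains an interval $[0,c]$ with $c>0$;
\item if $n\geq10k$, then $\Spec(P)=[0,M_P]$.
\end{enumerate}
\end{thm}

So for $n\geq8$ and $n\neq k$, the star body of a generic form has an admissible lattice if and only if its volume is finite. Some exceptional forms must be allowed in (1), since an integral form without non-trivial rational zeros has $m_P(\Z^k)\geq1$. We do not treat $n=k$ or the $25$ small pairs. For $k<n<10k$ we do not decide whether the generic spectrum has gaps above $M_P^*$.

The sections are arranged in the following way.
\begin{itemize}
\item Section \ref{Star} collects facts on star bodies and random lattices.
\item Section \ref{Interpolation} contains the interpolation results that we need.
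\item Section \ref{Low} proves Theorem \ref{Oppenheim}. The counting errors near $r$ general points of the cone $P=0$ behave independently in mean square. They are all large so rarely that a generic $\SL_k(\R)$-orbit avoids this event altogether.
\item Section \ref{Gaps} shows that small values of a generic or decomposable form of high degree are very sparse.
\item Section \ref{Measure} deduces that $M_P^*=M_P$ for these forms.
\item Section \ref{Intervals} proves Theorem \ref{Ray} and finishes the proofs of Theorems \ref{Decomposable} and \ref{Main}.
\end{itemize}
The plan of the last two sections, which is to find many almost extremal lattices and then prescribe the value of $P$ at one long vector, is taken from \cite{Kot}.

\section{Star bodies and random lattices}\label{Star}

Let $X_k=\SL_k(\R)/\SL_k(\Z)$ be the space of unimodular lattices, with Haar probability measure $\mu$. The function $m_P$ is upper semi-continuous and tends to zero in the cusp, so it attains its supremum $M_P$ \cite{Mahler}. If $P$ is $\R$-isotropic, a lattice through one of its zeros shows that $0\in\Spec(P)$. For $g\in\SL_k(\R)$ the map $P\mapsto P\circ g$ preserves Lebesgue measure on $\F$, because $\SL_k(\R)$ has no non-trivial characters.

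\begin{thm}[Siegel \cite{Siegel}]\label{Siegel}
For $k\geq2$ and a Borel function $f\geq0$ on $\R^k$,
$$\int_{X_k}\sum_{v\in\Lambda\setminus0}f(v)\,d\mu(\Lambda)=\int_{\R^k}f.$$
\end{thm}

Write $\R^k=\R\times\R^{k-1}$. For $\ell\in\R^{k-1}$ and $R>0$ set
$$u_\ell(y_1,y')=(y_1+\langle\ell,y'\rangle,y'),\qquad a_R(y_1,y')=(Ry_1,R^{-1/(k-1)}y').$$

\begin{thm}[Expanding horospheres {\cite[Proposition 2.2.1]{KM}}]\label{Horospheres}
Let $\Lambda\in X_k$, $f\in C_c(X_k)$, and let $\Pi\subset\R^{k-1}$ be a parallelepiped. The average of $f(a_Ru_\ell\Lambda)$ over $\ell\in\Pi$ tends to $\int f\,d\mu$ as $R\to\infty$.
\end{thm}

A form is \textit{nonsingular} if its gradient has no zero in $\CC^k\setminus0$. Almost every form is nonsingular.

\begin{lemma}\label{Volume}
Let $P$ be nonsingular and let $\Lambda\in X_k$.
\begin{enumerate}
\item For $|x|=1$, $0<\rho\leq\frac12$ and $t>0$,
$$\vol\{y:|y-x|\leq\rho,\ |P(y)|\leq t\}\ll_P\rho^{k-1}t.$$
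\item For $R\geq1$ and $T>0$,
$$\#\{v\in\Lambda:R\leq|v|\leq2R,\ |P(v)|\leq T\}\ll_{P,\Lambda}TR^{k-n}+R^{k-1}.$$
\item If $n>k$, then $V_P<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
A compact subset of $\R^k\setminus0$ is covered by finitely many cubes, on each of which some partial derivative of $P$ is bounded away from zero. Integrating first in that variable gives (1). For (2), choose coordinates with $\Lambda=\Z^k$ and dilate the cubes by $R$. There are $O(R^{k-1})$ choices for the other coordinates, and the distinguished one then lies in an interval of length $O(TR^{1-n})$. Finally, (1) and scaling show that $\{|P|\leq1\}$ meets the shell $R\leq|x|\leq2R$ in volume $O(R^{k-n})$, which gives (3).
\end{proof}

For nonsingular $P$, let $\sigma_P$ be the measure $|\nabla P|^{-1}dS$ on $Z_P=\{x\in\R^k\setminus0:P(x)=0\}$. If $w\in C_c^\infty(\R^k\setminus0)$, the image of $w\,dx$ under $P$ has a continuous compactly supported density. By the coarea formula its value at $0$ is $\sigma_P(w)$. Consequently
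$$\sigma_P(tE)=t^{k-n}\sigma_P(E),\qquad\sigma_{P\circ g}(g^{-1}E)=\sigma_P(E)\qquad(t>0,\ g\in\SL_k(\R)).$$
In particular $0<c_P<\infty$ when $P$ is $\R$-isotropic and $k>n$.

We say that a real form is \textit{decomposable in general position} if $P=L_1\cdots L_n$ with $n\geq k$ and any $k$ of the complex linear forms $L_i$ independent. By compactness there is then $c_0>0$ such that, for every $x\neq0$,
\begin{equation}\label{general}
|L_i(x)|<c_0|x|\quad\text{for at most $k-1$ indices $i$.}
\end{equation}

\begin{lemma}\label{Integrability}
Let $P$ be decomposable in general position and let $0<\gamma<1$. For $|x|=1$ and $0<\rho<\rho_0(P)$,
$$\int_{|y-x|\leq\rho}|P(y)|^{-\gamma}dy\ll_{P,\gamma}\rho^k\prod_{i}\max(|L_i(x)|,\rho)^{-\gamma}.$$
If $n>k$, then $V_P<\infty$.
\end{lemma}

\begin{proof}
A factor with $|L_i(x)|\geq2\rho\|L_i\|$ is comparable to $|L_i(x)|$ on the whole ball. By \eqref{general} the other factors number $b\leq k-1$. They are independent, and up to scalars they are permuted by complex conjugation. After one of finitely many real linear changes of variables, their product is a constant multiple of
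$$y_1\cdots y_a\,(y_{a+1}^2+y_{a+2}^2)\cdots(y_{b-1}^2+y_b^2).$$
The $(-\gamma)$-th power of its absolute value has integral $O(\rho^{k-\gamma b})$ over a box of side $O(\rho)$. This proves the estimate. The last assertion follows from $V_P=\frac1k\int_{|x|=1}|P|^{-k/n}dS$.
\end{proof}

\section{Preliminaries on interpolation}\label{Interpolation}

Fix an inner product on $\F$, and define the Veronese map $\nu:\R^k\to\F$ by $\langle Q,\nu(x)\rangle=Q(x)$.

\begin{defn}
A tuple $(u_1,\dots,u_r)$ of real or complex vectors is \textit{transverse} if the linear map $Q\mapsto(\nabla Q(u_1),\dots,\nabla Q(u_r))$ on forms of degree $n$ has rank $kr$.
\end{defn}

This property is invariant under linear changes of variables.

\begin{thm}[Alexander--Hirschowitz \cite{AH}, see also \cite{BO}]\label{AHthm}
Let $n\geq3$ and $r=\lfloor N/k\rfloor$. Unless $(n,k)$ is $(3,5)$, $(4,3)$, $(4,4)$ or $(4,5)$, a general $r$-tuple in $\CC^k$ is transverse.
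\end{thm}

None of the four exceptional pairs satisfies \eqref{cond}.

\begin{lemma}\label{Numerics}
Inequality \eqref{cond} holds in the ranges tabulated in the introduction.
\end{lemma}

\begin{proof}
It suffices that $(k-n)(N/k-1)>nk^2$, that is, $(1-n/k)(N/k^2-1/k)>n$. Both factors increase with $k$, since passing from $k$ to $k+1$ multiplies $N/k^2$ by $k(n+k)/(k+1)^2\geq1$. So we need only check the least $k$ in each range. For $n=3,\dots,7$ the inequality reads
$$1104>1083,\quad423>400,\quad568>405,\quad427>384,\quad1428>567.$$
For $k=n+1$, the quotient $N/k$ is the $n$-th Catalan number. At $n=8$ we get $1429>648$. Each later step multiplies the left side by at least $3$ and the right side by less than $2$.
\end{proof}

\begin{lemma}\label{OnCone}
Let $n\geq3$ and assume \eqref{cond}. For almost every $\R$-isotropic $P$, the transverse tuples have full $\sigma_P^{\otimes r}$-measure in $Z_P^r$.
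\end{lemma}

\begin{proof}
The complex forms vanishing on some transverse tuple form a constructible set. Take a transverse tuple $(u_i)$, and a form $P_0$ whose gradient at each $u_i$ is non-zero and annihilates $u_i$. Euler's identity gives $P_0(u_i)=0$. By the implicit function theorem, every form near $P_0$ vanishes on a nearby tuple, which is still transverse. So the constructible set has interior. It therefore contains a non-empty Zariski open set, and with it almost every real form.

Let $P$ be a nonsingular real form in this set. It is irreducible, since two factors in $k\geq3$ variables would have a common non-trivial zero. Hence $Y=\{z\in\CC^k\setminus0:P(z)=0\}$ is a connected complex manifold. Some $kr\times kr$ minor $\Delta(u_1,\dots,u_r)$ of the gradient map does not vanish identically on $Y^r$. Near a real point, $Y$ is the graph of a holomorphic function which is real at real arguments. If $\Delta$ vanished on a subset of $Z_P^r$ of positive measure, it would thus vanish on an open subset of $Y^r$, and so on all of $Y^r$.
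\end{proof}

\begin{defn}
For $U\subset\R^k$, let $\Gamma(U)\subset\F$ be the set of points within distance $1$ of $\{\alpha\nu(x):\alpha\in\R,\ x\in U\}$. We call $(U_1,\dots,U_r)$ \textit{separated} if there is a constant $C$ such that
$$y_i,y_i'\in\Gamma(U_i),\quad\sum_i y_i=\sum_i y_i'\quad\Longrightarrow\quad\max_i|y_i-y_i'|\leq C.$$
\end{defn}

\begin{lemma}\label{Separated}
Sufficiently small balls around the points of a real transverse tuple are separated.
\end{lemma}

\begin{proof}
Let $U_i$ be the ball of radius $\rho$ around $u_i$. Each of its points is a multiple of a point $x$ with $x-u_i\perp u_i$ and $|x-u_i|\ll\rho$. For two such points $x,x'$ and real $\alpha,\alpha'$, put
$$h=\frac{\alpha-\alpha'}{n}u_i+\alpha'(x-x').$$
The two terms are orthogonal, so $|h|\asymp|\alpha-\alpha'|+|\alpha'||x-x'|$. Since $d\nu_{u_i}(u_i)=n\nu(u_i)$, we have
$$\alpha\nu(x)-\alpha'\nu(x')=(\alpha-\alpha')\nu(x)+\alpha'(\nu(x)-\nu(x'))=d\nu_{u_i}(h)+O(\rho|h|).$$
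Thus $y_i-y_i'=d\nu_{u_i}(h_i)+O(1+\rho|h_i|)$ for some $h_i\in\R^k$. The map $(h_i)\mapsto\sum_i d\nu_{u_i}(h_i)$ is the adjoint of the gradient map, so it is injective. If $\sum y_i=\sum y_i'$, it follows that $\sum|h_i|\ll1+\rho\sum|h_i|$. For small $\rho$ this bounds the $h_i$.
\end{proof}

The last two lemmas are for forms of high degree. Vectors $v_1,\dots,v_p$ \textit{impose independent conditions in degree $q$} if a form of degree $q$ can take arbitrary prescribed values at them.

\begin{lemma}\label{Castelnuovo}
For $k\geq2$ and $q\geq1$ there is $C_0$ with the following property. Among any $C_0$ pairwise non-proportional non-zero vectors of $\R^k$ one can find, for some $2\leq d\leq k$, a set of $p=q(d-1)+1$ vectors lying in a $d$-dimensional subspace, any $d$ of which are independent. They impose independent conditions in degree $q$.
\end{lemma}

\begin{proof}
Let $D_1=2$, $D_d=2^{q(d-1)+1}D_{d-1}$ and $C_0=D_k$. Take the least $d$ for which some $d$-dimensional subspace $W$ contains at least $D_d$ of the vectors. Then $d\geq2$. Choose vectors in $W$ one at a time, avoiding every span of at most $d-1$ vectors already chosen. Until $p$ are chosen there are fewer than $2^p$ such spans, each containing fewer than $D_{d-1}$ of the vectors. So a choice is always possible.

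The last assertion is Castelnuovo's classical observation. Given $v_i$, split the other vectors into $q$ groups of $d-1$. For each group take a linear form vanishing on it but not at $v_i$, and multiply these forms.
\end{proof}

\begin{lemma}\label{Slabs}
Let $B\subset\F$ be a ball, and suppose that $v_1,\dots,v_p\in\Z^k$ impose independent conditions in degree $q\leq n$. Then
$$\vol\{Q\in B:|Q(v_i)|\leq T\text{ for all }i\}\ll_{B,p}T^p\prod_i|v_i|^{q-n}.$$
\end{lemma}

\begin{proof}
Choose monomials $G_1,\dots,G_p$ of degree $q$ with $\det(G_j(v_i))\neq0$. This determinant is an integer, so its absolute value is at least $1$. Since $p$ thin equatorial bands cannot cover the sphere, some linear form $L$ of norm $1$ has $|L(v_i)|\gg|v_i|$ for all $i$. The forms $H_j=L^{n-q}G_j$ are bounded, and
$$|\det(H_j(v_i))|\gg\prod_i|v_i|^{n-q}.$$
For any $Q$, the set of $t\in[0,1]^p$ for which $Q+\sum t_jH_j$ lies in the set under consideration therefore has measure $\ll T^p\prod|v_i|^{q-n}$. It is empty unless $Q$ lies in a fixed ball. Now integrate over $Q\in\F$ and use translation invariance.
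\end{proof}

\section{The star body problem for forms of low degree}\label{Low}

Throughout this section $n\geq3$, inequality \eqref{cond} holds, and $0\leq\kappa<\kappa_0$. Define $\eta>0$ by
\begin{equation}\label{eta}
3\eta=r(k-n-\kappa)-k^2(n+\kappa)=(r+k^2)(\kappa_0-\kappa).
\end{equation}
For a large parameter $R$ put
$$\theta=R^{-n-\kappa},\qquad\theta_0=R^{-(k-3)/(k-2)}.$$
Then $\theta\leq\theta_0$, $\theta_0\to0$ and $R\theta_0\to\infty$. Implied constants do not depend on $R$ or on the variable $s$ below.

\subsection{The smoothed counting function}

For a function $f$ on $\R$, write $f_\theta(t)=\theta^{-1}f(t/\theta)$. Let $\phi,\chi$ be real Schwartz functions with compactly supported Fourier transforms, with $\widehat\chi=1$ on $[-1,1]$. A \textit{weight} is a non-negative function $w\in C_c^\infty(\R^k\setminus0)$. For $Q\in\F$ and $s\in\R$ set
$$S_w(Q,s)=R^{-k}\sum_{v\in\Z^k}w(v/R)\,\phi_\theta\big(Q(v/R)-s\big),$$
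so that
\begin{equation}\label{count}
\sum_{v\in\Z^k}w(v/R)\,\phi\big(R^\kappa(Q(v)-\xi)\big)=R^{k-n-\kappa}S_w(Q,\xi R^{-n}).
\end{equation}
Let $A_w$ be the same sum as $S_w$ with $\phi_\theta$ replaced by $\phi_\theta*\chi_{\theta_0}$, and let $E_w=S_w-A_w$. With $e(t)=e^{2\pi it}$,
\begin{equation}\label{error}
E_w(Q,s)=R^{-k}\sum_vw(v/R)\int b(\alpha)\,e\big(\alpha\langle Q,\nu(v/R)\rangle-\alpha s\big)\,d\alpha.
\end{equation}
Here $b(\alpha)=\widehat\phi(\theta\alpha)(1-\widehat\chi(\theta_0\alpha))$ is bounded and supported where $\theta_0^{-1}\leq|\alpha|\ll\theta^{-1}$. The term $A_w$ has the expected size for every nonsingular form.

\begin{lemma}\label{MainTerm}
For fixed nonsingular $Q$, we have $A_w(Q,s)\to\sigma_Q(w)\int\phi$ as $R\to\infty$ and $s\to0$.
\end{lemma}

\begin{proof}
We have $\phi_\theta*\chi_{\theta_0}=h_{\theta_0}$ with $h=\phi_{\theta/\theta_0}*\chi$. Moreover $\int h=\int\phi$, and $|h(t)|+|h'(t)|\ll(1+|t|)^{-2}$ uniformly in $R$. Now $A_w$ is a Riemann sum of mesh $1/R$ for $f(x)=w(x)h_{\theta_0}(Q(x)-s)$. On a cube of the mesh meeting the support of $w$, the form $Q$ varies by $O(1/R)=o(\theta_0)$. The oscillation of $f$ on the cube is therefore
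$$\ll R^{-1}\theta_0^{-2}\big(1+|Q(x)-s|/\theta_0\big)^{-2}$$
for each of its points $x$. The image under $Q$ of Lebesgue measure near the support of $w$ has bounded density. Hence $A_w-\int f\ll(R\theta_0)^{-1}\to0$. Finally, if $D$ is the density of the image of $w\,dx$, then
$$\int f=\int h(t)D(s+\theta_0t)\,dt\longrightarrow D(0)\int\phi.\qedhere$$
\end{proof}

\subsection{Mean squares of the error}

\begin{lemma}\label{Pairs}
The number of pairs $v,v'\in\Z^k$ with $|v|\asymp|v'|\asymp R$ and $|v\wedge v'|\leq Y$ is $O(R^k+R^2Y^{k-1})$.
\end{lemma}

\begin{proof}
We may assume $|v_1|\gg R$. Fix $v_1,v_1'$ and let $d$ be their greatest common divisor. For $i\geq2$, the integer $v_1v_i'-v_1'v_i$ is a multiple of $d$, and so takes $O(1+Y/d)$ values. Each value determines $v_i$ modulo $v_1/d$, leaving $O(d)$ choices for $v_i$, and $v_i'$ is then determined. The total is
$$\ll\sum_{d\ll R}(R/d)^2(d+Y)^{k-1}\ll R^k+R^2Y^{k-1},$$
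since $k\geq3$.
\end{proof}

Let $\psi$ be a Schwartz function on $\F$ whose Fourier transform is supported in the unit ball.

\begin{lemma}\label{Variance}
We have $\displaystyle\int_\F|\psi(Q)E_w(Q,s)|^2dQ\ll R^{-(k-n-\kappa)}$.
\end{lemma}

\begin{proof}
Insert \eqref{error}, expand the square, and write $x=v/R$, $x'=v'/R$. The integral over $Q$ is bounded, and it vanishes unless
\begin{equation}\label{near}
|\alpha\nu(x)-\alpha'\nu(x')|\leq2.
\end{equation}
Given $\alpha,x,x'$, this confines $\alpha'$ to an interval of bounded length. It also forces $|\alpha||x\wedge x'|\ll1$. Indeed, if $x,x'$ are independent, take a unit vector $z\perp x'$ in their span, and pair the vector in \eqref{near} with the form $y\mapsto\langle y,x\rangle^{n-1}\langle y,z\rangle$. By Lemma \ref{Pairs} with $Y\asymp R^2/|\alpha|$, the mean square is
$$\ll R^{-2k}\int_{\theta_0^{-1}\leq|\alpha|\ll\theta^{-1}}\big(R^k+R^{2k}|\alpha|^{1-k}\big)d\alpha\ll R^{-k}\theta^{-1}+\theta_0^{k-2}.$$
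This equals $R^{n+\kappa-k}+R^{3-k}$, and $n\geq3$.
\end{proof}

This saving is far too small to control a whole $\SL_k(\R)$-orbit. For separated weights, however, the savings multiply. The argument is a multilinear version of the $L^4$ argument of Fefferman and C\'ordoba in restriction theory (see \cite{Fefferman}).

\begin{lemma}\label{Product}
Suppose that the supports of $w_1,\dots,w_r$ are separated, and put
$$F(Q,s)=\prod_{i=1}^r\psi(Q)E_{w_i}(Q,s).$$
Then $\int_\F|F(Q,s)|^2dQ\ll R^{-r(k-n-\kappa)}$.
\end{lemma}

\begin{proof}
By \eqref{error}, the Fourier transform $f_i$ of $\psi E_{w_i}(\cdot,s)$ is supported in $\Gamma(\operatorname{supp}w_i)$. The transform of $F(\cdot,s)$ is $f_1*\dots*f_r$. By separation, the integral defining this convolution at any given point runs over a set of bounded diameter. Cauchy--Schwarz gives
$$|f_1*\dots*f_r|^2\ll|f_1|^2*\dots*|f_r|^2.$$
Integrate, and apply Plancherel's theorem and Lemma \ref{Variance}.
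\end{proof}

\subsection{From almost every form to every lattice}

We now spend the saving on a supremum over $\SL_k(\R)$. Mean values are used in a similar way by Wooley \cite{Wooley} and by Chen and Shparlinski \cite{CS}, who bound Weyl sums for almost all values of some coefficients, uniformly in the others. Put $R_j=j^{2/\eta}$.

\begin{prop}\label{Uniform}
Suppose that the supports of $w_1,\dots,w_r$ are separated. For almost every $P\in\F$, for every $g\in\SL_k(\R)$, and for $R=R_j$ with $j$ sufficiently large,
$$\min_i|E_{w_i}(P\circ g,s)|\leq R^{-\eta/r}\qquad\text{for all }|s|\leq1.$$
\end{prop}

\begin{proof}
By a countable exhaustion, it suffices to treat $P$ in a ball $B$ and $g$ in a compact set $\Omega$. Choose $\psi$ with $|\psi(P\circ g)|\geq1$ for all such $P$ and $g$, and let $F$ be as in Lemma \ref{Product}.

The function $F$ on $\F\times\R$ is bounded, and its Fourier transform is supported in a ball of radius $O(\theta^{-1})$. So $F$ is unchanged by convolution with a fixed Schwartz function rescaled to width $\theta$. With $K(z)=\theta^{-N-1}(1+|z|/\theta)^{-N-2}$, Cauchy--Schwarz gives
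$$|F(z)|^2\ll(|F|^2*K)(z')\qquad\text{whenever }|z-z'|\ll\theta.$$
Since $\SL_k(\R)\times\R$ has dimension $k^2$, the set $\Omega\times[-1,1]$ has a $\theta$-net $(g_l,s_l)$ with $O(\theta^{-k^2})$ points. Each map $P\mapsto P\circ g_l$ preserves measure, and $\int K\ll1$. Hence
\begin{align*}
\int_B\sup_{g\in\Omega,\,|s|\leq1}|F(P\circ g,s)|^2dP&\ll\sum_l\int_\F(|F|^2*K)(Q,s_l)\,dQ\\
&\ll\theta^{-k^2}R^{-r(k-n-\kappa)}=R^{-3\eta},
\end{align*}
by Lemma \ref{Product} and \eqref{eta}. The supremum of $|F|$ is thus at most $R^{-\eta}$ outside a set of $P$ of measure $O(R^{-\eta})$. Since $\sum R_j^{-\eta}<\infty$, the Borel--Cantelli lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Oppenheim}]
For each rational $0<\beta<\frac12$, fix a function $\phi$ as above with
$$\phi\leq\mathbf 1_{[-1+\beta,1-\beta]},\qquad\int\phi\geq2-3\beta.$$
One can take Selberg's band-limited minorant \cite{Vaaler} and multiply it by $\omega(\epsilon t)$, where $\omega$ is a band-limited Schwartz function with $0\leq\omega\leq\omega(0)=1$ and $\epsilon$ is small. Fix also a non-negative $w_0\in C_c^\infty(\R^k)$ with $\sum_{a\in\Z^k}w_0(x-a)=1$. For each integer $l\geq1$, let $\mathcal W_l$ be the set of functions $w_0(lx-a)$ whose support avoids $0$.

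These data are countable. So almost every $\R$-isotropic $P$ is nonsingular, satisfies Lemma \ref{OnCone}, and satisfies Proposition \ref{Uniform} for every $\beta$ and every separated tuple from any $\mathcal W_l$. Fix such a $P$, a lattice $\Lambda=g\Z^k$, a target $\xi$, and $\beta$. Put $Q=P\circ g$ and $\mathcal D=\{x:|gx|<1\}$. Let $\mathcal W_l'$ be the finite set of weights in $\mathcal W_l$ supported in $\mathcal D$. As $l\to\infty$,
$$\sum_{w\in\mathcal W_l'}\sigma_Q(w)\to\sigma_Q(\mathcal D)=c_P,\qquad\sum_{\substack{w_1,\dots,w_r\in\mathcal W_l'\\ \text{not separated}}}\ \prod_i\sigma_Q(w_i)\to0.$$
Both limits follow from dominated convergence. Indeed, the second sum is the $\sigma_Q^{\otimes r}$-integral of a function bounded by $\mathbf 1_{\mathcal D^r}$. By Lemma \ref{Separated} this function vanishes at any given transverse tuple once $l$ is large, and by Lemma \ref{OnCone} almost every tuple is transverse. Fix $l$ so that the first sum exceeds $c_P-\beta$ and the second is less than $\beta^r$.

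At the scale $R_j$, call $w\in\mathcal W_l'$ \textit{bad} if $|E_w(Q,\xi R_j^{-n})|>R_j^{-\eta/r}$, and \textit{good} otherwise. For large $j$, Proposition \ref{Uniform} says that no $r$-tuple of bad weights is separated. Hence $\big(\sum_{w\text{ bad}}\sigma_Q(w)\big)^r<\beta^r$, and the good weights have total mass greater than $c_P-2\beta$.

Let $R_j\leq R\leq R_{j+1}$. Since $R_{j+1}/R_j\to1$, we have $(1-\beta)R_j^{-\kappa}\leq R^{-\kappa}$ for large $j$. The good weights sum to at most $\mathbf 1_{\mathcal D}$. By \eqref{count} at the scale $R_j$ and Lemma \ref{MainTerm}, the number of vectors counted in the theorem is therefore at least
$$R_j^{k-n-\kappa}\sum_{w\text{ good}}S_w(Q,\xi R_j^{-n})\geq R_j^{k-n-\kappa}\big((2-3\beta)(c_P-2\beta)-o(1)\big).$$
Letting $\beta\to0$ gives the lower bound. Density follows by taking $\kappa>0$, and by scaling for lattices of other covolumes.
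\end{proof}

\section{Gap principles}\label{Gaps}

We turn to forms of finite volume. We know nothing in advance about the Diophantine properties of an extremal lattice, so we need estimates that allow no exceptions among the lattices with $m_P(\Lambda)>0$.

\subsection{The case of generic forms}

The next bound has the same shape as Mumford's gap principle for rational points on curves \cite{Mumford}.

\begin{thm}\label{GenericGap}
Let $k\geq3$ and $n\geq10k$. There is $C=C(n,k)$ such that for almost every $P\in\F$, for every $\Lambda\in X_k$ and every $R\geq R_0(P,\Lambda)$, at most $C$ primitive vectors $v\in\Lambda$ satisfy
$$R\leq|v|\leq R^2,\qquad|P(v)|\leq|v|^k.$$
\end{thm}

\begin{proof}
Let $q=4k$ and $\eta=1/(8nk^2)$, and take $C_0$ from Lemma \ref{Castelnuovo}. Fix a ball $B\subset\F$ and a compact set $\Omega\subset\SL_k(\R)$. Let $\mathcal E_R$ be the set of $P\in B$ for which there are $g\in\Omega$ and $C_0$ pairwise non-proportional vectors $v\in\Z^k$ with
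$$R^{1-\eta}\leq|gv|\leq R,\qquad|P(gv)|\leq R^k.$$
We claim that $\vol(\mathcal E_R)\ll R^{-1/2}$. The theorem then follows from the Borel--Cantelli lemma along powers of $2$ and an exhaustion by countably many $B$ and $\Omega$. This is because, for large $R$, a bounded number of the intervals $[2^{j(1-\eta)},2^j]$ cover $[R,R^2]$.

For $P\in\mathcal E_R$, Lemma \ref{Castelnuovo} selects $p=4k(d-1)+1$ of these vectors, say $v_1,\dots,v_p$, spanning a subspace $W$ of some dimension $2\leq d\leq k$. The first $d$ of them determine $W$, and $W$ contains $O(R^d)$ integer vectors of length $O(R)$. So for a given $d$ the number of possible tuples is
$$\ll R^{kd+d(p-d)}.$$
Fix a tuple. The values $P(gv_i)$ depend on $g$ only through $g|_W$, which lies in a bounded subset of a space of dimension $kd$. We can thus choose
$$\ll R^{(n-k)kd}$$
elements $g_l\in\Omega$ such that each $g\in\Omega$ has $\|(g-g_l)|_W\|\leq R^{k-n}$ for some $l$. For this $l$ we have $|P(g_lv_i)|\ll R^k$ for all $i$. By Lemma \ref{Slabs}, applied to $Q=P\circ g_l$, these inequalities define a set of $P\in B$ of measure
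$$\ll R^{kp-(1-\eta)(n-4k)p}.$$
Since $\eta np\leq\frac12$, the product of the three bounds is $O(R^{1/2-J})$, where
$$J=p(n-5k-d)-kd(n-k+1)+d^2.$$
It remains to see that the integer $J$ is positive. It increases with $n$, because $p>kd$. At $n=10k$ it equals
$$k^2(11d-20)-k(4d^2-3d-5)+d(d-1).$$
For $d=2$ this is $(2k-1)(k-2)>0$. For $3\leq d\leq k$ it is at least $k(7d^2-17d+5)>0$.
\end{proof}

\subsection{The case of decomposable forms}

Here no genericity is needed. We adapt the method of boxes and determinants used by Schmidt \cite{SchmidtNorm} and Thunder \cite{Thunder} for integral forms. The hypothesis $m_P(\Lambda)>0$ takes the place of integrality.

\begin{thm}\label{DecomposableGap}
Let $P$ be decomposable in general position with $n>(k+1)^2/4$, and suppose that $m_P(\Lambda)>0$. For $T\geq2$ and $R\geq16$, the number of primitive $v\in\Lambda$ with $|v|\leq R$ and $|P(v)|\leq T$ is
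$$\ll_{P,\Lambda}T^{k/n}(\log T)^n(\log\log R)^{k-1}.$$
\end{thm}

\begin{proof}
We show by induction on $d$ that a $d$-dimensional subspace $W$ spanned by lattice vectors contains $\ll T^{k/n}(\log T)^n(\log\log R)^{d-1}$ solutions, uniformly in $W$. This is clear for $d=1$, so let $d\geq2$.

Let $a_i$ be the norm of $L_i$ on $W_\CC=W\otimes\CC$. Then $0<a_i\ll1$, so $H=(a_1\cdots a_n)^{-1/n}\gg1$. For $v\in W\setminus0$ put
$$\rho=\frac{|v|}{H},\qquad\lambda_i=\frac{|L_i(v)|}{a_i|v|}\leq1,\qquad\text{so that}\quad|P(v)|=\rho^n\lambda_1\cdots\lambda_n.$$
Every non-zero vector of $\Lambda\cap W$ has $\rho\gg1$, since $m_P(\Lambda)>0$. By Minkowski's theorem,
\begin{equation}\label{covolume}
\operatorname{covol}(\Lambda\cap W)\gg H^d.
\end{equation}
Let $A\geq2k$ be a large constant, depending only on $P$ and $\Lambda$.

\medskip\noindent\textbf{Case I: solutions with $\rho\leq T^A$.}
Here $T^{-nA}\ll\lambda_i\leq1$, so each $|L_i(v)|=a_iH\rho\lambda_i$ lies in one of $O(\log T)$ dyadic intervals $[b_i/2,b_i]$. If a choice of intervals is realized by a solution, then $\prod b_i\leq2^nT$. The corresponding solutions lie in the symmetric convex body
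$$\mathcal C=\{x\in\R^k:|L_i(x)|\leq b_i\text{ for all }i\}.$$
For a suitable $\tau\asymp T^{-1/n}$ we have $|P|<m_P(\Lambda)$ on $\tau\mathcal C$. The translates of $\frac\tau2\mathcal C$ by $\Lambda$ are then disjoint, so $\mathcal C$ contains at most $(1+2/\tau)^k\ll T^{k/n}$ lattice points. This case contributes $O(T^{k/n}(\log T)^n)$ solutions.

\medskip\noindent\textbf{Case II: solutions with $\rho>T^A$.}
We show that these lie in $O(\log\log R)$ proper subspaces of $W$, which completes the induction. The implied constants in this case do not depend on $A$. Splitting into $n!$ subcases, we may assume $\lambda_1\leq\dots\leq\lambda_n$. By \eqref{general} we have $\lambda_k\gg1$. With $j=k-d+1$ it follows that
\begin{equation}\label{lambdas}
(\lambda_1\lambda_{j+1}\cdots\lambda_k)^j\leq\lambda_1\cdots\lambda_k\ll T\rho^{-n}.
\end{equation}

We construct linear forms $\ell_1,\dots,\ell_d$ on $W_\CC$, depending only on $W$ and the subcase. Put $\ell_1=L_1/a_1$. Suppose that $\ell_1,\dots,\ell_{t-1}$ are chosen and that their common kernel $W_t\subset W_\CC$ has dimension $d-t+1$. The common kernel of $L_1,\dots,L_{k-d+t}$ in $\CC^k$ has dimension $d-t$, so some unit vector of $W_t$ is orthogonal to it. At this vector one of those $k-d+t$ forms has absolute value $\gg1$. We take that form as $\ell_t$.

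In an orthonormal basis of $W$, the determinant of $(\ell_1,\dots,\ell_d)$ has absolute value $\prod_{t\geq2}\|\ell_t|_{W_t}\|\gg1$. Also $|\ell_1(v)|=\lambda_1|v|$, and $|\ell_t(v)|\ll\lambda_{k-d+t}|v|$ for $t\geq2$. Since $dj\leq(k+1)^2/4<n$, we have $n/j\geq d+1/k$. Together with \eqref{lambdas} and $T\leq\rho^{1/(2k)}$, this gives
\begin{equation}\label{small}
\prod_{t=1}^d\frac{|\ell_t(v)|}{|v|}\ll\rho^{-d-1/(2k)}.
\end{equation}

Let $\eta=1/(8k^2)$. As $\rho\ll R$, the range of $\rho$ is covered by $O(\log\log R)$ intervals $[X,X^{1+\eta}]$ with $X\geq2^A$. For each $X$, cover the bounded range of the ratios $|\ell_t(v)|/|v|$ by $[0,X^{-k-1}]$ and by $O(1)$ intervals $[y,yX^\eta]$. Classify the solutions by the intervals that contain $\rho$ and the $d$ ratios. There are $O(\log\log R)$ classes. If $v_1,\dots,v_d$ lie in one class, then \eqref{small} gives
$$|\det(\ell_t(v_i))|\ll(HX^{1+\eta})^d\max\big(X^{-k-1},X^{\eta d-d-1/(2k)}\big)\leq H^dX^{-1/(4k)}.$$
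For large $A$, this and \eqref{covolume} force $v_1,\dots,v_d$ to be linearly dependent. Each class therefore spans a proper subspace of $W$.
\end{proof}

\section{The measure of almost extremal lattices}\label{Measure}

We perturb an extremal lattice at random, at a scale chosen with the help of Section \ref{Gaps}. For small $\epsilon>0$, let $h=\exp Y$, where $Y$ is uniformly distributed in the ball of radius $\epsilon$ in $\mathfrak{sl}_k(\R)$.

\begin{lemma}\label{Random}
For each unit vector $x$, the random vector $hx$ lies within $O(\epsilon)$ of $x$ and has density $O(\epsilon^{-k})$, uniformly in $x$.
\end{lemma}

\begin{proof}
The map $Y\mapsto Yx$ sends $\mathfrak{sl}_k(\R)$ onto $\R^k$. Let $\pi_x$ be the orthogonal projection onto its kernel. Then $Y\mapsto(\exp(Y)x,\pi_xY)$ is a bi-Lipschitz diffeomorphism on a fixed neighborhood of $0$, with constants independent of $x$. Integrate out the second coordinate.
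\end{proof}

If $m_P(h\Lambda)\geq t$ with positive probability, then $M_P^*\geq t$. To bound $m_P(h\Lambda)$ from below it is enough to consider primitive vectors.

\begin{prop}\label{GenericDensity}
Let $n>k$, and let $P$ be a nonsingular form satisfying the conclusion of Theorem \ref{GenericGap}. Then $M_P^*=M_P$.
\end{prop}

\begin{proof}
We may assume $M=M_P>0$. Take $\Lambda$ with $m_P(\Lambda)=M$ and fix $\delta>0$. Constants may depend on $P,\Lambda,\delta$. Call a primitive $v\in\Lambda$ \textit{dangerous} if $|P(hv)|<M-\delta$ for some possible value of $h$. We have $|P(hv)-P(v)|\ll\epsilon|v|^n$ and $|P(v)|\geq M$. So there is $c>0$ such that every dangerous vector satisfies
\begin{equation}\label{danger}
\epsilon|v|^n\geq c,\qquad|P(v)|\leq c^{-1}\epsilon|v|^n.
\end{equation}
By Lemmas \ref{Random} and \ref{Volume}(1), the probability that $|P(hv)|\leq M$ is $O(1/(\epsilon|v|^n))$. Hence
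\begin{equation}\label{union}
\mathbb P\big(m_P(h\Lambda)<M-\delta\big)\ll\sum_{v\text{ dangerous}}\frac1{\epsilon|v|^n}.
\end{equation}

If $v$ is dangerous and $|P(v)|>|v|^k$, then \eqref{danger} gives $|v|\geq R_*:=(c/\epsilon)^{1/(n-k)}$. By Lemma \ref{Volume}(2), these vectors contribute
$$\ll\sum_{R=2^iR_*,\ i\geq0}\frac{\epsilon R^k+R^{k-1}}{\epsilon R^n}\ll\epsilon+R_*^{-1},$$
which tends to $0$ with $\epsilon$.

The other dangerous vectors belong to the set $\mathcal V$ of primitive vectors with $|P(v)|\leq|v|^k$. For every $A>1$, Theorem \ref{GenericGap} provides arbitrarily large $R$ such that no element of $\mathcal V$ has length in $[R,AR]$. Take $\epsilon=cR^{-n}$. By \eqref{danger}, the dangerous elements of $\mathcal V$ then have length greater than $AR$. Each dyadic range contains at most $C$ of them, so they contribute $O(A^{-n})$.

Choosing $A$ and then $R$ large makes the probability in \eqref{union} less than $1$. Thus $M_P^*\geq M-\delta$ for every $\delta>0$.
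\end{proof}

\begin{prop}\label{DecomposableDensity}
If $P$ is decomposable in general position and $n>(k+1)^2/4$, then $M_P^*=M_P$.
\end{prop}

\begin{proof}
Again let $m_P(\Lambda)=M=M_P>0$ and fix $\delta>0$. Since $n>k$, we may also fix $\gamma$ with $k/n<\gamma<1$. For primitive $v\in\Lambda$ put $\lambda(v)=\min_i|L_i(v)|/|v|>0$. If $C$ is a large constant and $\lambda(v)\geq C\epsilon$, then $h$ changes each factor $L_i(v)$ by a small proportion, so that $|P(hv)|\geq(1-\delta)M$. For any $v$, Markov's inequality and Lemmas \ref{Integrability} and \ref{Random} give
$$\mathbb P\big(|P(hv)|\leq M\big)\ll\prod_i\max\big(|L_i(v)|,\epsilon|v|\big)^{-\gamma}\leq|P(v)|^{-\gamma}\Big(\frac{\lambda(v)}{\epsilon}\Big)^{\gamma}.$$

For $j\geq0$, let $\omega_j$ be the sum of $|P(v)|^{-\gamma}$ over the primitive $v$ with $2^{-j-1}<\lambda(v)\leq2^{-j}$. If $j\leq J$ and $|P(v)|\leq T$, then $|v|\leq2^{J+1}T^{1/n}$. By Theorem \ref{DecomposableGap}, for large $J$,
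$$\sum_{j\leq J}\omega_j\ll\sum_{T=2,4,8,\dots}T^{k/n-\gamma}(\log T)^n\big(\log(J+\log T)\big)^{k-1}\ll(\log J)^{k-1}.$$
Let $p_l$ be the probability that $m_P(h\Lambda)<(1-\delta)M$ when $\epsilon=2^{-l}$. For $l\geq l_0$ we have
$$p_l\ll\sum_{j\geq l-O(1)}2^{-\gamma(j-l)}\omega_j,$$
and therefore
$$\sum_{l_0\leq l\leq J}p_l\ll\sum_{j\leq2J}\omega_j+\sum_{j>2J}2^{-\gamma j/2}\omega_j\ll(\log J)^{k-1}=o(J).$$
So some $p_l$ is less than $1$, and $M_P^*\geq(1-\delta)M$.
\end{proof}

\section{Lattices through a fixed vector and intervals in the spectrum}\label{Intervals}

To realize an exact value $t$, we condition a random lattice to contain a distant point at which $|P|=t$. Conditional measures of this kind were studied by Marklof and Str\"ombergsson \cite[\S7]{MS}. We prove the two properties that we need.

Let $k\geq3$. Choose $\Lambda'\in X_{k-1}$ according to Haar measure, and then choose $\ell$ uniformly in $\R^{k-1}$ modulo the dual lattice of $\Lambda'$. Let $\mu_0$ be the law of $u_\ell(\Z\times\Lambda')$. For $x\neq0$, choose $o_x\in\mathrm{SO}(k)$ with $x=|x|\,o_xe_1$, and let $\mu_x$ be the image of $\mu_0$ under $o_xa_{|x|}$. Then $\Lambda\cap\R x=\Z x$ for $\mu_x$-almost every $\Lambda$.

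\begin{lemma}\label{Palm}\leavevmode
\begin{enumerate}
\item For every Borel set $E\subset\R^k$, the $\mu_x$-mean of $\#(\Lambda\cap E\setminus\R x)$ is $\vol(E)$.
\item For every open $\mathcal O\subset X_k$, we have $\liminf_{|x|\to\infty}\mu_x(\mathcal O)\geq\mu(\mathcal O)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we may replace $\mu_x$ by $\mu_0$ and $x$ by $e_1$, since $o_xa_{|x|}$ preserves volume. For $y'\in\Lambda'\setminus0$, the number $\langle\ell,y'\rangle$ is uniformly distributed modulo $1$. Given $\Lambda'$, the mean is therefore
$$\sum_{y'\in\Lambda'\setminus0}\operatorname{length}\big(E\cap(\R\times\{y'\})\big).$$
Now apply Theorem \ref{Siegel} in dimension $k-1\geq2$.

For (2), Theorem \ref{Horospheres} for each $\Lambda'$ and dominated convergence give
$$\int f(a_R\Lambda)\,d\mu_0(\Lambda)\to\int f\,d\mu\qquad(f\in C_c(X_k)).$$
The rotates of $f$ form a compact family in the uniform norm, and they all have the same integral. So $\int f\,d\mu_x\to\int f\,d\mu$ as $|x|\to\infty$. It remains to approximate $\mathbf 1_{\mathcal O}$ from below.
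\end{proof}

\begin{proof}[Proof of Theorem \ref{Ray}]
The body $K_t=\{|P|\leq t\}$ has volume $t^{k/n}V_P$, and its non-zero lattice points come in pairs. By Theorem \ref{Siegel}, $\mu(m_P<t)\leq t^{k/n}V_P/2$. This gives $M_P^*\geq(2/V_P)^{n/k}$.

We know that $0\in\Spec(P)$. Let $0<t<M_P^*$, so that $p=\mu(m_P>t)>0$. Choose a closed ball $B$ about the origin with $\vol(K_t\setminus B)<p/2$. The set $\mathcal O$ of lattices with no non-zero point in the compact set $K_t\cap B$ is open, and $\mu(\mathcal O)\geq p$.

Since $P$ is $\R$-isotropic, it takes arbitrarily small non-zero values on the unit sphere. So there are arbitrarily long vectors $x$ with $|P(x)|=t$. By Lemma \ref{Palm}(2) we can choose one with $\mu_x(\mathcal O)>p/2$. By Lemma \ref{Palm}(1), the $\mu_x$-probability of having a point in $K_t\setminus B$ off the line $\R x$ is less than $p/2$. Hence some lattice $\Lambda$ has $\Lambda\cap\R x=\Z x$ and no point of $K_t$ off that line. It satisfies $m_P(\Lambda)=|P(x)|=t$.
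\end{proof}

\begin{proof}[Proof of Theorem \ref{Decomposable}]
A complex linear form in $k\geq3$ variables has a non-trivial real zero, so $P$ is $\R$-isotropic. By Lemma \ref{Integrability}, $V_P<\infty$. Theorem \ref{Ray} and Proposition \ref{DecomposableDensity} give $M_P>0$ and $[0,M_P)\subset\Spec(P)$. The endpoint is attained by an extremal lattice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Part (1) follows from Theorem \ref{Oppenheim} and Lemma \ref{Numerics}. Part (2) follows from Lemma \ref{Volume}(3) and Theorem \ref{Ray}. If $n\geq10k$, then Theorem \ref{GenericGap} and Proposition \ref{GenericDensity} give $M_P^*=M_P$ for almost every $P$. Since $M_P\in\Spec(P)$, Theorem \ref{Ray} yields (3).
\end{proof}

Small values are not always so sparse when $n$ is close to $k$. On a tangent plane to its real cone, a ternary quartic has the form $y^2q(x,y)$. It is therefore bounded on $\gg\log R$ primitive vectors of length at most $R$ in any lattice that meets this plane in the ring of integers of a real quadratic field. The following question thus calls for a further idea.

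\medskip
\textbf{Question:} \textit{Is $\Spec(P)$ an interval for almost every $\R$-isotropic form whenever $n>k$?}

\end{document}
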